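\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\LARGE Phaseless inverse backscattering problems in 2-d}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let a plane wave fall on a compactly supported potential $q(x)$, $x\in\R^2$, and let a distant detector record only the intensity of the wave which returns to the transmitter. As the direction and the frequency vary, one obtains a single real function of two variables. Thus, the data are both phaseless and non-overdetermined. We prove that they determine $q$ up to a translation, provided that $q$ has one sign and a regular profile along the edge of its support. Inside, $q$ is an arbitrary bounded real function. We prove the same for the refractive index of an acoustic medium.

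To the best of our knowledge, these results are new even when the phase is measured. In that case the question is the inverse backscattering problem. Uniqueness for it has been known for small or generic potentials, or under restrictions on the difference of two potentials (section 1.2). Our proof is two-dimensional, and it does not settle the 3-d problem.

Let $\delta$ be a real Lipschitz function on $\R^2$ such that $D=\{\delta>0\}$ is nonempty, bounded and connected. Assume that each point of $\partial D$ has a neighborhood in which $\partial_e\delta\geq c>0$ a.e., for some unit vector $e$. For example, $\delta$ can be the signed distance to the boundary of a Lipschitz domain. Let $F$ be a positive nondecreasing function on $(0,\infty)$. We say that $q$ has a \emph{regular edge} if
\begin{gather}
q\in L^\infty(\R^2)\ \text{is real valued},\qquad q=0\ \text{outside of } D, \label{q1}\\
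C^{-1}F(\delta(x))\leq \pm q(x)\leq CF(\delta(x))\quad\text{whenever } 0<\delta(x)<t_1, \label{q2}
\end{gather}
for some such $\delta,F$, some numbers $C,t_1>0$ and one choice of the sign.

Condition (\ref{q2}) concerns only an arbitrarily thin layer along $\partial D$. It allows a jump, a zero of finite order, or a zero of infinite order such as $e^{-1/\delta}$. It is preserved when any bounded real function with compact support in $D$ is added to $q$.

\subsection{The first main result}

Let $\Sp$ be the unit circle, $\omega\in\Sp$ and $k>0$. The forward problem is
\begin{gather}
\Delta u+k^2u-q(x)u=0\ \text{ in }\R^2,\qquad u=e^{ikx\cdot\omega}+u_s, \label{schr}\\
\partial_{|x|}u_s-iku_s=o(|x|^{-1/2}),\quad |x|\to\infty. \label{rad}
\end{gather}
It has a unique solution $u\in H^2_{loc}(\R^2)$, see, e.g. \cite{CK}. The scattering amplitude $A$ is defined by
\[
u_s(r\theta)=-\frac{e^{i\pi/4}}{\sqrt{8\pi k}}\,\frac{e^{ikr}}{\sqrt r}\,A(k,\theta,\omega)+O(r^{-3/2}),\qquad \theta\in\Sp,\ r\to\infty .
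\]
The backscattering amplitude is $a(k,\omega)=A(k,\omega,-\omega)$. Replacing $q(x)$ with $q(x-y)$ multiplies $a$ by $e^{-2iky\cdot\omega}$. Hence, $|a|$ does not detect translations. Fix an open interval $\Lambda\subset(0,\infty)$ and an open arc $\Sp_0\subset\Sp$, both nonempty and arbitrarily small.

\medskip
\textbf{Inverse Problem 1 (IP1).} Find a potential $q$ with a regular edge, up to a translation, from the values of $|a(k,\omega)|^2$ for $k\in\Lambda$, $\omega\in\Sp_0$. The domain $D$, the profile $F$ and the sign in (\ref{q2}) are not given.

\medskip
\textbf{Theorem 1.} \emph{Let each of the potentials $q_1,q_2$ have a regular edge, and let $a_1,a_2$ be their backscattering amplitudes. If}
\begin{equation}
|a_1(k,\omega)|=|a_2(k,\omega)|,\qquad\forall k\in\Lambda,\ \forall\omega\in\Sp_0, \label{data}
\end{equation}
\emph{then there exists $y\in\R^2$ such that $q_2(x)=q_1(x-y)$ a.e.}

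\medskip
\textbf{Corollary 1.} \emph{If, in addition, $a_1=a_2$ on $\Lambda\times\Sp_0$, then $q_1=q_2$.}

\medskip
\textbf{Remark 1.} Let a potential in $\R^3$ be independent of $x_3$. A plane wave of energy $E$, which makes the angle $\vartheta$ with the $x_3$-axis, leads to (\ref{schr}) with $k=\sqrt E\sin\vartheta$. For such potentials Theorem 1 therefore requires only one energy.

\medskip
We now describe the idea of the proof and its main difficulty. In the Born approximation the data are the modulus of the Fourier transform of $q$, which does not even distinguish $q(x)$ from $-q(x)$ or $q(-x)$. So multiple scattering has to be used. The fundamental solution in the plane contains $\ln k$. Continuing $|a|^2$ repeatedly around $k=0$, we obtain infinitely many relations at each frequency. They concern a compact self-adjoint operator $K$ on $L^2(\Sp)$, which has the same eigenfunctions as the scattering matrix. For every eigenvalue, they give the sum of the squares of suitably chosen eigenfunctions, up to a factor common to all eigenvalues.

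For a simple eigenvalue this sum determines the eigenfunction. For a double one it is only a product of two analytic functions, and zeros might move from one factor to the other. This resembles the obstacle created by Blaschke factors in \cite{Kl}. It cannot be dismissed, since a potential with a threefold rotational symmetry has multiple eigenvalues at all frequencies.

We do not locate these zeros. Instead, we consider the squared distance $d_l$ between the spans of the first $2l+1$ eigenfunctions of the two potentials. The regular edge yields $d_l=O(l^{-2})$, while the equality of the products yields $d_{l-1}\leq(1+Ck/l)d_l$. For small $k$ the two estimates are compatible only if $d_l=0$ for all large $l$. Then the two scattering matrices differ by an operator of finite rank, and this forces the potentials to coincide.

\subsection{Published results}

The problem of inversion from cross sections is discussed in Chapter X of \cite{CS}. Klibanov \cite{Kl} proved the first phaseless uniqueness theorems in 3-d, for near field data. The data there are over-determined, unless the source is nonzero throughout the unknown domain. It is pointed out in \cite{Kl} that, for point sources, over-determination had not been removed even with the phase. A reconstruction formula was given in \cite{KR}. Uniqueness from phaseless far fields was obtained with the help of known additional scatterers \cite{Nov,ZG} or of superpositions of plane waves \cite{XZZ}. In \cite{XZZ} the eigenvalues of the far field operator play a role.

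For backscattering with the phase, Eskin and Ralston \cite{ER3,ER2} proved local results near generic potentials. Stefanov proved uniqueness for generic pairs \cite{St2} and for pairs with $q_1\geq q_2$ \cite{St1}. Rakesh and Uhlmann \cite{RU} proved it when the angular derivatives of $q_1-q_2$ are controlled by $q_1-q_2$. Singularities of a planar potential were recovered in \cite{OPS}. Recently the support was determined under a sign condition in \cite{HZZZ}, where phaseless data are named as a direction for further work. For the acoustic equation, uniqueness is known for media close to a homogeneous one \cite{SU,Wa}. A different non-overdetermined problem, with two opposite incident waves, was solved in \cite{RS}.

Several of our tools come from earlier work. Relations between scattering matrices on different sheets of $\ln k$ belong to the theory of resonances \cite{ST,CH}. Lemma 2(a) is a weighted form of an inequality of Friedrichs \cite{Fr}, and the operator (\ref{vek}) is due to Vekua \cite{Ve}. Lemma 4 is a version of the discreteness of transmission eigenvalues for contrasts having a sign near the boundary \cite{Sy}. Planar orthogonal polynomials were used in \cite{FP} to study rapidly decaying eigenvalues in a different problem.

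In section 2 we state the acoustic result. Section 3 contains the proof of Theorem 1, and section 4 contains the proof of Theorem 2.

\section{Another problem and result}

Replace (\ref{schr}) with
\begin{equation}
\Delta u+k^2(1+q(x))u=0\ \text{ in }\R^2,\qquad u=e^{ikx\cdot\omega}+u_s, \label{ac}
\end{equation}
where $\operatorname{ess\,inf}(1+q)>0$. Keep the condition (\ref{rad}) and the definitions of $A$ and $a$. Up to a known factor, $|a|^2$ is now the monostatic radar cross section of a dielectric cylinder with the permittivity $1+q$.

\medskip
\textbf{Inverse Problem 2 (IP2).} Find the coefficient $q$ in (\ref{ac}), up to a translation, from the values of $|a|^2$ on $\Lambda\times\Sp_0$.

\medskip
\textbf{Theorem 2.} \emph{For $j=1,2$ let $q_j$ have a regular edge and $\operatorname{ess\,inf}(1+q_j)>0$. Let $a_j$ be the backscattering amplitude for (\ref{ac}) with $q=q_j$. If (\ref{data}) holds, then $q_2$ is a translate of $q_1$. If $a_1=a_2$ on $\Lambda\times\Sp_0$, then $q_1=q_2$.}

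\medskip
The contrast may be large and discontinuous, and nothing is assumed about the rays.

\section{Proof of Theorem 1}

In subsections 3.1--3.3 we treat both equations, written as
\[
-\Delta u-k^2u+\kappa qu=0,\qquad \kappa=1\ \text{ or }\ \kappa=-k^2 .
\]
Translations preserve (\ref{data}). So we assume that $0\in D\subset\{|x|\leq R\}$ for both potentials. We identify $x$ with $z=x_1+ix_2$ and $\omega$ with $\zeta=\omega_1+i\omega_2$. The index $j=1,2$ is omitted when only one potential is involved. Constants $C$ may depend on $q_1,q_2$, but not on $k$ or on the integer $l$ below.

\subsection{Functions $a$ and $b$}

Give $\Sp$ the uniform measure of total mass one. For $k>0$ and $f\in L^2(\Sp)$ set
\[
(Hf)(x)=\int_\Sp e^{ikx\cdot\omega}f(\omega)\,d\omega,\quad x\in D,\qquad (\J f)(\omega)=\overline{f(-\omega)} .
\]
The map $\J$ is an antiunitary involution, $\J(fg)=\J f\,\J g$ and $H\J f=\overline{Hf}$. The operator $HH^*$ on $L^2(D)$ has the kernel $J_0(k|x-x'|)$. The series for the Hankel function gives
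\[
\tfrac i4H_0^{(1)}(k|x|)=G_k(x)+t(k)J_0(k|x|),\qquad t(k)=\frac i4-\frac{\ln k}{2\pi},
\]
where $G_k(x)+(2\pi)^{-1}J_0(k|x|)\ln|x|$ is an entire function of $k^2|x|^2$ with real coefficients.

Let $G(k,t)$ be the convolution with $G_k+tJ_0(k|\cdot|)$. It is compact on $L^2(D)$ and entire in $(k,t)\in\C^2$. Whenever the inverse exists, put
\[
T(k,t)=(I+\kappa qG(k,t))^{-1}q,\qquad b(k,t,\omega)=\int_De^{-ikx\cdot\omega}\,T(k,t)e^{-ikx\cdot\omega}\,dx .
\]
By the Lippmann--Schwinger equation, $T(k,t(k))$ exists for $k>0$, and $A(k,\cdot,\cdot)$ is the kernel of $\kappa H^*T(k,t(k))H$. Also, for $k>0$,
\begin{equation}
a(k,\omega)=\kappa\, b(k,t(k),\omega),\qquad \overline{b(k,t,\omega)}=b(k,\bar t,-\omega). \label{ab}
\end{equation}

By the analytic Fredholm theorem we can fix a real $t_0$ such that $T(1,t_0)$ exists for both potentials. Then $T=T(k,t_0)$ exists for both of them for all $k\in\C$ outside of a closed discrete set $Z$. For $k>0$, $k\notin Z$, define
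\[
K=H^*TH .
\]
Since $T$ is real and symmetric, $K$ is self-adjoint and commutes with $\J$. Its kernel is real analytic. Hence, $K$ is of trace class, and its eigenfunctions with nonzero eigenvalues are real analytic.

For a real $\lambda\neq0$ set
\[
\sigma_\lambda=\sum_\phi\phi\,\J\phi ,
\]
where $\phi$ runs over an orthonormal basis of $\ker(K-\lambda)$. This is the value of the kernel of the spectral projection at $(\omega,-\omega)$, so it does not depend on the basis. We can choose a basis with $\J\phi=\phi$, and then $\sigma_\lambda=\sum\phi^2$. If $\lambda$ is not an eigenvalue, then $\sigma_\lambda=0$.

Since $G(k,t_0+s)=G(k,t_0)+sHH^*$, the operator $T(k,t_0+s)$ exists whenever $I+\kappa sK$ is invertible, in particular for all non-real $s$. Moreover,
\begin{equation}
H^*T(k,t_0+s)H=(I+\kappa sK)^{-1}K. \label{res}
\end{equation}
Taking the kernels at $(\omega,-\omega)$, we obtain
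\begin{equation}
b(k,t_0+s,\omega)=b(k,t_0,\omega)-\kappa s\sum_\lambda\frac{\lambda^2\sigma_\lambda(\omega)}{1+\kappa s\lambda}. \label{ser}
\end{equation}
Here $\sum\lambda^2|\sigma_\lambda(\omega)|<\infty$ by Bessel's inequality. Since $\sum|\lambda|<\infty$, multiplication by $\prod(1+\kappa s\lambda)$ shows that $b(k,\cdot,\omega)$ is a quotient of two entire functions of exponential type zero. Let $\mathcal F$ be the field of all such quotients. By Jensen's formula, an element of $\mathcal F$ which vanishes on an infinite arithmetic progression is zero.

\medskip
\textbf{Lemma 1.} \emph{Assume (\ref{data}), and let $k>0$, $k\notin Z$. Suppose that for each $j=1,2$ and each $\omega\in\Sp$ there is $\lambda$ with $\sigma^j_\lambda(\omega)\neq0$. Then there exists a nowhere vanishing function $g$ on $\Sp$ such that}
\begin{equation}
\sigma^2_\lambda(\omega)=g(\omega)\sigma^1_\lambda(\omega),\qquad\forall\lambda\in\R\setminus\{0\},\ \forall\omega\in\Sp. \label{sig}
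\end{equation}
\emph{Also, $a_1$ does not vanish identically on $\Lambda\times\Sp_0$.}

\medskip
\textbf{Proof.} By real analyticity, (\ref{data}) holds for all $\omega\in\Sp$. Denote
\[
\Phi_j(k,t,\omega)=b_j(k,t+i/4,\omega)\,b_j(k,t-i/4,-\omega).
\]
By (\ref{ab}), $|a_j(e^\nu,\omega)|^2=\kappa^2\Phi_j(e^\nu,-\nu/2\pi,\omega)$ for real $\nu$. The right hand side is meromorphic in $\nu\in\C$. Hence, it is the same for $j=1,2$.

Take $\nu=\ln k+2\pi in$, $n\in\mathbb Z$. The numbers $-\nu/2\pi\pm i/4$ are not real, so all inverses exist at these points. Thus, $\Phi_1(k,\cdot,\omega)-\Phi_2(k,\cdot,\omega)\in\mathcal F$ vanishes on an arithmetic progression, and therefore identically.

The residue of (\ref{ser}) at $s=-1/(\kappa\lambda)$ is $\sigma_\lambda(\omega)/\kappa$. Hence, $b_j(k,\cdot,\omega)\not\equiv0$ for every $\omega$. The function $g(t,\omega)=b_2(k,t,\omega)/b_1(k,t,\omega)$ satisfies
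\[
g(t+i/4,\omega)\,g(t-i/4,-\omega)=1 .
\]
Using this for both $\omega$ and $-\omega$, we get $g(t+i,\omega)=g(t,\omega)$. A periodic element of $\mathcal F$ is constant. So $g$ does not depend on $t$, and comparison of the residues gives (\ref{sig}).

If $a_1$ vanished on $\Lambda\times\Sp_0$, then the same continuation would give $\Phi_1(k,\cdot,\omega)\equiv0$, which is false. $\square$

\subsection{Lemmata 2--5}

The goal of this subsection is Lemma 5, which describes the eigenfunctions of $K$ with small eigenvalues. Let $D_1=\{\delta\geq t_1\}$. Put $\mu=|q|$ on $D\setminus D_1$ and $\mu=1$ on $D_1$. Then $\mu$ is bounded, it has a positive lower bound on each compact subset of $D$, and $|q|\leq C\mu$. Let $\|\cdot\|_\mu$ be the norm of $L^2(\mu)=L^2(D,\mu\,dx)$, and let $\mathcal A$ be the closure in this space of the polynomials in $z$.

\medskip
\textbf{Lemma 2.} \emph{(a) If $c\in\C$ and $p,r$ are polynomials in $z$ vanishing at $0$, then}
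\[
|c|+\|p\|_\mu+\|r\|_\mu\leq C\|c+p+\bar r\|_\mu .
\]
\emph{(b) The operator $\partial^{-1}p(z)=\int_0^zp(s)\,ds$ extends to a compact operator on $\mathcal A$.}

\medskip
\textbf{Proof.} Cover $\partial D$ by finitely many open rectangles, each with a side parallel to the corresponding vector $e$. Choose them so that $\delta<0$ on the lower side and $\delta>0$ on the closed upper quarter. Let $t\geq0$ be small. On each segment of a rectangle parallel to $e$, the set $\{\delta>t\}$ is an interval, and the distance from its point $x$ to its lower end is at most $(\delta(x)-t)/c$. The one-dimensional Hardy inequality on these intervals gives
\begin{equation}
\int_{\delta>t}|f|^2dx\leq C\int_{\delta>t}(\delta-t)^2|\nabla f|^2dx+C\int_{D'}|f|^2dx,\qquad 0\leq t\leq t_2, \label{hardy}
\end{equation}
for $f\in C^1(\R^2)$. Here $D'\Subset D$ is a fixed domain containing $0$. Fix a domain $D''$ with $D'\Subset D''\Subset D$, and take $t_2>0$ so small that $\delta>t_2$ on $D''$.

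The function $h=c+p+\bar r$ is harmonic, and $|\nabla h|^2=|\nabla p|^2+|\nabla r|^2$. Caccioppoli's inequality with the cut-off function $(\delta-t)_+$ gives
\[
\int_{\delta>t}(\delta-t)^2|\nabla h|^2dx\leq C\int_{\delta>t}|h|^2dx .
\]
By interior estimates, $|c|$ and the $L^2(D')$ norms of $p,r$ do not exceed $C\|h\|_{L^2(D'')}$. Hence, (\ref{hardy}) proves (a) with $\mu$ replaced by the indicator of $\{\delta>t\}$, uniformly in $t\in[0,t_2]$. Square this inequality and integrate it against $dF(t)$ over $[0,t_2)$, with the mass $F(0+)$ at $t=0$. The resulting weight is comparable with $\mu$. This proves (a).

In the same way, (\ref{hardy}) with $f=\partial^{-1}p$ gives
\[
\|\partial^{-1}p\|_\mu\leq C\|\delta p\|_\mu+C\|p\|_{L^2(D'')} .
\]
A weakly null sequence in $\mathcal A$ is bounded and tends to zero locally uniformly in $D$. Since $\delta=0$ on $\partial D$, the right hand side tends to zero along such a sequence. This proves (b). $\square$

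\medskip
Let $p_0=1$. Let $p_m=z^m+\dots$, $m\geq1$, be obtained by orthogonalizing $z,z^2,\dots$ in $L^2(\mu)$. Then $p_m/z$ is a monic orthogonal polynomial for the weight $|z|^2\mu$. By Fej\'er's theorem, the zeros of such a polynomial lie in the convex hull of the support. So all zeros of $p_m$ lie in $\{|z|\leq R\}$. By the minimal property of orthogonal polynomials, $\|p_{m+1}\|_\mu\leq\|zp_m\|_\mu\leq R\|p_m\|_\mu$. Hence,
\begin{equation}
\gamma_m:=\frac{(k/2)^m}{m!}\|p_m\|_\mu\qquad\text{satisfies}\qquad\frac{\gamma_{m+1}}{\gamma_m}\leq\frac{kR}{2(m+1)}. \label{gap}
\end{equation}

For $m\geq1$ write
\[
p_m=\sum_n(-1)^n\binom mn c_{m,n}z^{m-n},\qquad c_m=c_{m,1},
\]
where $c_{m,n}=0$ for $n\geq m$. For $n\leq m$ the number $c_{m,n}$ is the mean product of $n$ zeros of $p_m$ drawn without replacement, while $c_m^n$ is the same mean with replacement. The probability of a repetition is at most $n^2/2m$. Also, expanding $zp_m$ in $p_1,\dots,p_{m+1}$, we find
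\[
(m+1)c_{m+1}-mc_m=(zp_m,p_m)_\mu/\|p_m\|_\mu^2,
\]
which is at most $R$ in modulus. Therefore, for all $m\geq1$ and $n\geq0$,
\begin{equation}
|c_{m,n}|\leq R^n,\qquad|c_{m,n}-c_m^n|\leq\frac{n^2R^n}{m},\qquad|c_{m+1}-c_m|\leq\frac{2R}{m+1}. \label{cm}
\end{equation}

In $L^2(\Sp)$ we use the orthonormal basis $e_m=\zeta^m$, $e_{-m}=\J e_m=(-1)^m\zeta^{-m}$, $m\geq0$. Let $P_l$ be the orthogonal projection onto the span of $e_m$, $|m|\leq l$, and let $Q_l=I-P_l$. Define operators $\Gamma$ and $W$ by $\Gamma e_m=\gamma_{|m|}e_m$, $We_0=e_0$ and
\[
We_m=\zeta^m\sum_{n\geq0}\frac{c_{m,n}}{n!}\Big(\frac{-ik}{2\zeta}\Big)^n,\qquad We_{-m}=\J We_m,\qquad m\geq1 .
\]
Regarding $c_l$ also as a point of $\R^2$, put
\[
U_l=e^{-ikc_l\cdot\omega}=\exp\Big(-\frac{ik}2\big(c_l\zeta^{-1}+\bar c_l\zeta\big)\Big),\qquad W_l=U_l^{-1}W .
\]
Multiplication by $U_l$ is unitary and commutes with $\J$.

\medskip
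\textbf{Lemma 3.} \emph{Let $0<k\leq1$ and $l\geq1$. In each row and each column of the matrices of $W-I$ and $W_l-I$, the sum of the moduli of the entries is at most $Ck$. For $l'=l-1$ and $l'=l$, the sum of the moduli of all entries of $P_{l'}W_lQ_{l'}$ is at most $Ck/l$.}

\medskip
\textbf{Proof.} The first assertion follows from $|c_{m,n}|\leq R^n$ and the series for $U_l^{-1}$. Let $m\geq l$. Then
\[
W_le_m=\zeta^me^{ik\bar c_l\zeta/2}+\zeta^mr_m,\qquad r_m=U_l^{-1}\sum_{n\geq1}\frac{c_{m,n}-c_l^n}{n!}\Big(\frac{-ik}{2\zeta}\Big)^n .
\]
By (\ref{cm}), $|c_{m,n}-c_l^n|\leq2n^2R^n(1+m-l)/l$. The norm $\sum_n2^{|n|}|\hat f(n)|$, where $\hat f(n)$ are the Fourier coefficients, is submultiplicative. So in this norm $r_m$ is at most $Ck(1+m-l)/l$.

If $m>l'$, then $P_{l'}$ annihilates the first term of $W_le_m$. The sum of the moduli of the coefficients of $P_{l'}(\zeta^mr_m)$ is at most $C2^{l-m}k(1+m-l)/l$. Sum this over $m$, and use $\J$ for negative indices. $\square$

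\medskip
For $k\in\C$ define $\V_k:\mathcal A\to L^2(\mu)$ by
\begin{equation}
\V_kp=\sum_{n\geq0}\frac{(-k^2\bar z/4)^n}{n!}\,\partial^{-n}p . \label{vek}
\end{equation}
The power series of the Bessel functions gives
\begin{equation}
He_m=i^mJ_m(k|z|)e^{im\arg z}=\frac{(ik/2)^m}{m!}\V_kz^m,\qquad m\geq0. \label{bes}
\end{equation}
Define $B_k:L^2(\Sp)\to L^2(\mu)$ by
\[
B_ke_m=i^m\V_kp_m/\|p_m\|_\mu,\qquad B_ke_{-m}=\overline{B_{\bar k}e_m},\qquad m\geq0 .
\]
By Lemma 2, $B_0$ is bounded and bounded below, and $B_k-B_0$ is compact and entire in $k^2$. All functions in the range of $B_k$ solve $(\Delta+k^2)v=0$ in $D$. For $k>0$, (\ref{bes}) gives $HW=B_k\Gamma$.

Let $k\notin Z$ and $G=G(k,t_0)$. Multiplication by $q$ is bounded from $L^2(\mu)$ to $L^2(D)$, and
\begin{equation}
T=q-\kappa qG(I+\kappa qG)^{-1}q . \label{T}
\end{equation}
Hence, the formula
\[
(M(k)f,h)=\int_D(TB_kf)\,\overline{B_{\bar k}h}\,dx
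\]
defines a bounded operator on $L^2(\Sp)$, holomorphic in $k\in\C\setminus Z$. For $k>0$,
\begin{equation}
W^*KW=\Gamma M(k)\Gamma. \label{fact}
\end{equation}

\textbf{Lemma 4.} \emph{Let $M_0=\pm B_0^*B_0$, with the sign from (\ref{q2}). Then $M(k)-M_0$ is compact, and $M(k)$ is invertible for all $k$ outside of a countable set.}

\medskip
\textbf{Proof.} The second term of (\ref{T}) contributes a compact operator, since $G$ is compact. The function $q\mp\mu$ vanishes outside of $D_1$, and restriction to $D_1$ is compact on solutions of the Helmholtz equation. As $B_k-B_0$ is compact, the first assertion follows. The operator $\pm M_0$ is positive and invertible. By the analytic Fredholm theorem, it suffices to show that $M(k)$ is injective for one $k$. Take $k=i\tau\notin Z$ with a large $\tau>0$. Then $\kappa>0$, and $V=\kappa q$ satisfies $\tau^2+V\geq\tau^2/C$.

Let $M(k)f=0$. Put $v=B_kf$, $w=-\kappa GTv$ and $u=v+w$, where the convolution $w$ is considered in the whole plane. By (\ref{T}), $Tv=qu$. Thus, $qu$ is orthogonal to the range of $B_k$, in particular to all functions $J_m(k|z|)e^{im\arg z}$, $m\in\mathbb Z$. By the addition theorem for cylinder functions, $w=0$ for $|x|>R$. Also, $w\in H^2(\R^2)$ and
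\[
(-\Delta+\tau^2)w=-Vu,\qquad(-\Delta+\tau^2+V)w=-Vv .
\]
Multiply these equations by $\bar w$, integrate and use $\int Vu\bar v\,dx=0$. We obtain
\begin{equation}
\begin{split}
\int_DV|u|^2dx&=-\int_{\R^2}\big(|\nabla w|^2+\tau^2|w|^2\big)dx\leq0,\\
\int_DV|v|^2dx&=\int_{\R^2}\big(|\nabla w|^2+(\tau^2+V)|w|^2\big)dx\geq0 .
\end{split} \label{te}
\end{equation}

In $D$ we have $\Delta u=(\tau^2+V)u$ and $\Delta v=\tau^2v$. Caccioppoli's inequality, with a cut-off function which equals $1$ on $D_1$ and is supported in $D$, gives
\[
\int_{D_1}|u|^2dx\leq C\tau^{-2}\int_{D\setminus D_1}\mu|u|^2dx .
\]
Hence, $\pm\int_Dq|u|^2dx\geq\frac12\|u\|_\mu^2$ for large $\tau$. The same is true for $v$.

If the sign is plus, then the first line of (\ref{te}) gives $u=w=0$, so $v=0$. If it is minus, then the second line gives $v=0$. Finally, by (\ref{vek}) the Taylor series of $B_kf-B_0f$ at $0$ is divisible by $z\bar z$. The series of the harmonic function $B_0f$ has no terms divisible by $z\bar z$. Hence, $B_0f=0$ and $f=0$. $\square$

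\medskip
We call $k>0$ \emph{admissible} if $k\notin Z$ and $M(k)$ is invertible for both potentials. Only countably many $k>0$ are excluded. For a small admissible $k$ the operator $W$ is invertible by Lemma 3, and $K$ is injective by (\ref{fact}). List the eigenvalues of $K$, with multiplicities, so that $|\lambda_1|\geq|\lambda_2|\geq\dots$. We say that $\lambda_{2l}$ and $\lambda_{2l+1}$ form the \emph{level} $l$. Let $\Pi_l$ be the orthogonal projection onto the span of the first $2l+1$ eigenfunctions. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_{HS}$.

\medskip
\textbf{Lemma 5.} \emph{There exist $k_0,C>0$ with the following property. For each admissible $k<k_0$ there is a number $L(k)$ such that for all $l\geq L(k)$}
\begin{gather}
C^{-1}\gamma_l^2\leq|\lambda_{2l+1}|\leq|\lambda_{2l}|\leq C\gamma_l^2, \label{e1}\\
\|\Pi_l-U_lP_lU_l^{-1}\|_{HS}\leq Ck/l, \label{e2}
\end{gather}
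\emph{and the range of $\Pi_l-\Pi_{l-1}$ has an orthonormal basis $\psi_l,\J\psi_l$ with}
\begin{equation}
\max_\Sp|\psi_l-U_l\zeta^l|\leq Ck/l . \label{e3}
\end{equation}

It is essential for us that $C$ does not depend on $k$, although $L(k)$ does.

\medskip
\textbf{Proof.} Fix a small admissible $k$ and write $M=M(k)$. Constants which may depend on $k$ are denoted by $C_k$. All limits are taken as $l\to\infty$.

\emph{Step 1. Rough location of the eigenvalues.} For large $l$, the operator $P_lMP_l$ has an inverse on the range of $P_l$, with the norm at most $C_k$. Otherwise there would be a sequence of unit vectors $f_l=P_lf_l$ with $P_lMf_l\to0$. Since $M$ is injective, it would tend to zero weakly. Then $(M-M_0)f_l\to0$, which contradicts the definiteness of $M_0$.

Consequently, the singular value of $\Gamma M\Gamma$ with the number $2l+1$ is at least $\gamma_l^2/C_k$. Next, let $P=P_{l-1}$. The operator $N=M-MP(PMP)^{-1}PM$ satisfies $PN=NP=0$ and $\|N\|\leq C_k$. Hence, $\|\Gamma N\Gamma\|\leq C_k\gamma_l^2$. As $M-N$ has rank at most $2l-1$, the singular value with the number $2l$ is at most $C_k\gamma_l^2$. By (\ref{fact}), this proves (\ref{e1}) with $C_k$ in place of $C$. By (\ref{gap}), consecutive high levels are separated. So $\Pi_l$ is a spectral projection and commutes with $\J$.

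\emph{Step 2. Constants independent of $k$.} Let $K\phi=\lambda\phi$ and $\|\phi\|=1$, where $\lambda$ belongs to the level $l$. Put $f=W^{-1}\phi$ and $\xi=\Gamma f/\gamma_l$. By (\ref{fact}),
\begin{equation}
\Gamma M\xi=\frac{\lambda}{\gamma_l}W^*\phi,\qquad\lambda=\gamma_l^2(M\xi,\xi). \label{xi}
\end{equation}
Hence, $\|P_{l-1}M\xi\|\leq C_k\gamma_l/\gamma_{l-1}\to0$. Also, $\|Q_{l-1}\xi\|\leq\|f\|\leq2$. By Step 1, $\|\xi\|\leq C_k$. Every weak limit point of the vectors $\xi$ is annihilated by $M$. So they tend to zero weakly, and $(M-M_0)\xi\to0$. Therefore,
\[
\|\xi\|^2\leq C|(M_0\xi,\xi)|\leq C\|\xi\|\,\|Q_{l-1}\xi\|+o(1).
\]
Thus, $\|\xi\|+\|M\xi\|\leq C$ for large $l$. In particular,
\begin{equation}
\|P_nf\|\leq C\gamma_l/\gamma_n,\qquad n<l. \label{low}
\end{equation}
By (\ref{xi}), $\|Q_lW^*Wf\|\leq C_k\gamma_{l+1}/\gamma_l\to0$. Since $\|W-I\|\leq Ck$, we get $\|Q_lf\|\leq Ck+o(1)$. If $k_0$ is small, then this and (\ref{low}) give $\|\xi\|\geq\|(P_l-P_{l-1})f\|\geq1/2$ for large $l$. Now the second equality in (\ref{xi}) proves (\ref{e1}).

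\emph{Step 3. Projections.} The range of $I-\Pi_l$ is spanned by the eigenfunctions of the levels above $l$. Applying (\ref{low}) to them and using (\ref{gap}), we obtain
\[
\|P_lW^{-1}(I-\Pi_l)\|_{HS}\leq Ck/l .
\]
We have $P_lU_l^{-1}=P_lW_lP_lW^{-1}+P_lW_lQ_lW^{-1}$. So Lemma 3 gives $\|P_lU_l^{-1}(I-\Pi_l)\|_{HS}\leq Ck/l$. For two orthogonal projections of the same finite rank,
\begin{equation}
\|\Pi-\Pi'\|_{HS}^2=2\|\Pi(I-\Pi')\|_{HS}^2=2\tr\Pi(I-\Pi'). \label{hs}
\end{equation}
This proves (\ref{e2}).

\emph{Step 4. Uniform estimate.} Let $\|h\|_*=\sum_n|\hat h(n)|$, so that $\max|h|\leq\|h\|_*$. From (\ref{gap}), (\ref{e1}), (\ref{xi}) and the bounds for $\xi$ and $M\xi$,
\[
\|P_{l-1}f\|_*\leq C\sum_{m<l}\frac{\gamma_l}{\gamma_m}\leq\frac{Ck}l,\qquad
\|Q_lW^*\phi\|_*\leq C\sum_{m>l}\frac{\gamma_m}{\gamma_l}\leq\frac{Ck}l .
\]
Let $h=U_l^{-1}\phi$. Then $h=W_lf$, and Lemma 3 gives $\|P_{l-1}h\|_*\leq Ck/l$. Also, $W^*\phi=W_l^*h$. Hence,
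\[
Q_lW_l^*Q_lh=Q_lW^*\phi-(P_lW_lQ_l)^*h .
\]
The right hand side is at most $Ck/l$ in the norm $\|\cdot\|_*$. In the same norm, $Q_lW_l^*Q_l$ differs from $Q_l$ by at most $Ck$. Hence, $\|Q_lh\|_*\leq Ck/l$.

Choose orthonormal eigenfunctions $\phi_1,\phi_2$ of the level $l$ which are fixed by $\J$. We have shown that $U_l^{-1}\phi_1$ and $U_l^{-1}\phi_2$ are uniformly within $Ck/l$ of the real plane with the orthonormal basis
\[
(e_l+e_{-l})/\sqrt2,\qquad(e_l-e_{-l})/(i\sqrt2).
\]
After a real orthogonal transformation of the pair $\phi_1,\phi_2$, they are uniformly within $Ck/l$ of these two functions. Then $\psi_l=(\phi_1+i\phi_2)/\sqrt2$ satisfies (\ref{e3}). $\square$

\subsection{Comparison of two potentials}

\textbf{Lemma 6.} \emph{Assume (\ref{data}). There exist $y\in\R^2$ and $k_1>0$ such that, after $q_2(x)$ is replaced with $q_2(x+y)$, the operator $K_1-K_2$ has finite rank for every admissible $k<k_1$.}

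\medskip
\textbf{Proof.} Let $k<k_0$ be admissible and let $l$ be large.

\emph{Step 1. The levels coincide.} By (\ref{e3}), the sum of $\sigma_\lambda$ over the distinct eigenvalues of the level $l$ is
\begin{equation}
2\psi_l\,\J\psi_l=2(-1)^le^{-2ikc_l\cdot\omega}+O(k/l). \label{sum}
\end{equation}
It has no zeros, so Lemma 1 applies. An eigenvalue $\lambda$ of a high level is either simple or double. Accordingly, $\sigma_\lambda$ is either the square of an eigenfunction or the function (\ref{sum}). In both cases $\sigma_\lambda\not\equiv0$. By (\ref{sig}), the spectra of $K_1$ and $K_2$ coincide as sets near zero.

Within one level the ratio of the moduli of the eigenvalues is bounded, while between consecutive levels it tends to infinity. Hence, there is an integer $s$ such that, for all large $l$, the level $l$ of $K_1$ and the level $l+s$ of $K_2$ are the same set. By (\ref{e1}),
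\begin{equation}
C^{-1}\leq k^s\rho_{l,s}\leq C\ \text{ for large } l,\qquad
\rho_{l,s}=\frac{l!\,\|p^2_{l+s}\|_{\mu_2}}{2^s(l+s)!\,\|p^1_l\|_{\mu_1}}, \label{shift}
\end{equation}
where the superscripts label the potentials. The numbers $\rho_{l,s}$ do not depend on $k$, and $\rho_{l,s+1}/\rho_{l,s}\to0$ as $l\to\infty$. So $s$ does not depend on $k$. Since (\ref{shift}) holds with the same $C$ for arbitrarily small $k$, we conclude that $s=0$.

\emph{Step 2. The translation.} Summing (\ref{sig}) over the level $l$ and using (\ref{sum}), we obtain
\[
g(\omega)=e^{-2iky_l\cdot\omega}+O(k/l)
\]
uniformly on $\Sp$, where $y_l$ is the value of $c_l$ for $q_2$ minus its value for $q_1$. We have $|y_l|\leq2R$, and we may assume that $8k_0R\leq1$. It follows that $y_l$ has a limit $y$, that $g=e^{-2iky\cdot\omega}$ and that $|y_l-y|\leq C/l$. The vector $y$ does not depend on $k$.

Replace $q_2(x)$ with $q_2(x+y)$. Then $K_2$ becomes $e^{iky\cdot\omega}K_2e^{-iky\cdot\omega}$. Now (\ref{sig}) holds with $g=1$, and (\ref{e2}), (\ref{e3}) hold for both operators with the same function $U_l$, namely that of $q_1$. By (\ref{cm}) we also have
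\begin{equation}
\|\Pi^j_{l-1}-U_lP_{l-1}U_l^{-1}\|\leq Ck/l,\qquad j=1,2. \label{e4}
\end{equation}

\emph{Step 3. Almost monotonicity.} Let $d_l=\tr\Pi^1_l(I-\Pi^2_l)$. By (\ref{hs}) and (\ref{e2}),
\begin{equation}
0\leq d_l\leq Cl^{-2}. \label{dec}
\end{equation}
We claim that for large $l$
\begin{equation}
d_{l-1}\leq(1+Ck/l)\,d_l. \label{mon}
\end{equation}
Write $\varepsilon=k/l$, and let $\psi^1,\psi^2$ be the functions $\psi_l$ of the two operators. Multiply $\psi^2$ by a unimodular constant so that $(\psi^2,\psi^1)>0$. This constant is $1+O(\varepsilon)$. So (\ref{e3}) is preserved, and $\psi^2\J\psi^2$ does not change. Put
\[
\eta=\psi^2-\psi^1=U_l\zeta^l\chi,\qquad\psi=\tfrac12(\psi^1+\psi^2).
\]
Then $(\eta,\psi)=0$. Next, (\ref{sig}) gives $\psi^2\J\psi^2=\psi^1\J\psi^1$, that is,
\[
\eta\,\J\psi+\psi\,\J\eta=0 .
\]
Split $\chi=\chi_-+\chi_0+\chi_+$ into the parts with negative, zero and positive frequencies. Since $\psi=U_l\zeta^l+O(\varepsilon)$ uniformly, the last two relations imply
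\[
|\chi_0|\leq C\varepsilon\|\chi\|,\qquad\|\chi+\J\chi\|\leq C\varepsilon\|\chi\| .
\]
The isometry $\J$ interchanges positive and negative frequencies. Hence, $\|\chi_-\|\leq\|\chi_+\|+C\varepsilon\|\chi\|$. For large $l$ this gives
\begin{equation}
\|\chi\|\leq C\|\chi_+\|,\qquad\|\chi_-\|\leq(1+C\varepsilon)\|\chi_+\|. \label{chi}
\end{equation}

Denote
\[
\alpha=\|(I-\Pi^2_l)\psi^1\|=\|(I-\Pi^2_l)\eta\|,\qquad\beta=\|\Pi^1_{l-1}\psi^2\|=\|\Pi^1_{l-1}\eta\| .
\]
By (\ref{e2}), (\ref{e4}) and (\ref{chi}),
\begin{align*}
\alpha&\geq\|Q_l(\zeta^l\chi)\|-C\varepsilon\|\chi\|\geq(1-C\varepsilon)\|\chi_+\|,\\
\beta&\leq\|P_{l-1}(\zeta^l\chi)\|+C\varepsilon\|\chi\|\leq\|\chi_-\|+C\varepsilon\|\chi\|\leq(1+C\varepsilon)\|\chi_+\| .
\end{align*}
So $\beta^2\leq(1+C\varepsilon)\alpha^2$.

The pair $\psi^j,\J\psi^j$ is an orthonormal basis of the range of $\Pi^j_l-\Pi^j_{l-1}$, and all projections involved commute with $\J$. Therefore, with $d'=\tr\Pi^1_{l-1}(I-\Pi^2_l)\geq0$,
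\[
d_l=d'+2\alpha^2,\qquad d_{l-1}=d'+2\beta^2 .
\]
This proves (\ref{mon}).

\emph{Step 4. Finite rank.} Choose $k_1\leq k_0$ such that $Ck_1\leq1$ for the constant $C$ in (\ref{mon}). Let $k<k_1$. For large $l$ and all $n>l$, (\ref{mon}) gives $d_l\leq(n/l)\,d_n$. Letting $n\to\infty$ and using (\ref{dec}), we obtain $d_l=0$. Thus, $\Pi^1_l=\Pi^2_l$ for all large $l$.

Consider a high level. By Step 1, it is the same set of eigenvalues for $K_1$ and $K_2$. If this set has one element, then both operators equal the same multiple of the identity on the range of $\Pi_l-\Pi_{l-1}$. If it has two elements, then both eigenvalues are simple. By (\ref{sig}), the corresponding eigenfunctions, chosen to be fixed by $\J$, have equal squares. Being real analytic, they agree up to a sign. Hence, $K_1=K_2$ on the range of $I-\Pi_l$ for large $l$. $\square$

\subsection{Proof of Theorem 1}

Now $\kappa=1$. Translate $q_2$ as in Lemma 6. There is an integer $r$ such that $\operatorname{rank}(K_1-K_2)\leq r$ for uncountably many $k$. By (\ref{res}), $A_1-A_2$ is the kernel of
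\[
(I+sK_1)^{-1}(K_1-K_2)(I+sK_2)^{-1},\qquad s=t(k)-t_0 .
\]
Hence, for these $k$ and arbitrary directions $\theta_m,\omega_n\in\Sp$,
\begin{equation}
\det\big[(A_1-A_2)(k,\theta_m,\omega_n)\big]_{m,n=0}^r=0. \label{det}
\end{equation}
The determinant is real analytic in $k>0$, so (\ref{det}) holds for all $k>0$.

Let $f=q_1-q_2$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The Born formula at high energies (see, e.g. formula (3.4) in \cite{Nov}) gives
\[
(A_1-A_2)(k,\theta,\omega)=\hat f(k(\theta-\omega))+O(1/k),\qquad k\to\infty,
\]
uniformly in $\theta,\omega$. Suppose that $f\neq0$. Choose pairwise non-parallel vectors $\xi_0,\dots,\xi_r\neq0$ with $\hat f(\xi_m)\neq0$. For large $k$ choose $\theta_m,\omega_m$ with $k(\theta_m-\omega_m)=\xi_m$, both tending to a unit vector orthogonal to $\xi_m$. Then $k|\theta_m-\omega_n|\to\infty$ for $m\neq n$. By the Riemann--Lebesgue lemma, the determinant in (\ref{det}) tends to $\prod_m\hat f(\xi_m)\neq0$. This contradiction shows that $f=0$. $\square$

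\medskip
\textbf{Proof of Corollary 1.} By Theorem 1, $q_2(x)=q_1(x-y)$, so $a_2=e^{-2iky\cdot\omega}a_1$. By Lemma 1, $a_1\neq0$ on a nonempty open subset of $\Lambda\times\Sp_0$. On this subset $e^{-2iky\cdot\omega}=1$. Hence, $y=0$. $\square$

\section{Proof of Theorem 2}

Now $\kappa=-k^2$, and we use low frequencies instead of high ones. Translate $q_2$ as in Lemma 6. Again, there is an integer $r$ such that $\operatorname{rank}(K_1-K_2)\leq r$ for uncountably many $k$. By (\ref{bes}), for $m,n\geq0$,
\[
(K_je_m,e_n)=\frac{(ik/2)^m(-ik/2)^n}{m!\,n!}\,X^j_{mn}(k),\qquad
X^j_{mn}(k)=\int(T_j\V_kz^m)\,\overline{\V_{\bar k}z^n}\,dx .
\]
The functions $X^j_{mn}$ are meromorphic in $k\in\C$. They are regular at $k=0$, because $\kappa=0$ there, and $X^j_{mn}(0)=\int q_jz^m\bar z^n\,dx$. Each minor of order $r+1$ of the matrix $[X^1_{mn}(k)-X^2_{mn}(k)]$ has uncountably many zeros, and so it vanishes identically. Setting $k=0$, we find that the matrix
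\[
\Big[\int_{\R^2}(q_1-q_2)\,z^m\bar z^n\,dx\Big]_{m,n\geq0}
\]
has finite rank.

Luecking's theorem \cite{Lu} states that a compactly supported complex measure $\nu$ on $\C$, for which the matrix $[\int z^m\bar z^n\,d\nu]_{m,n\geq0}$ has finite rank, is a finite linear combination of point masses. Since $q_1-q_2\in L^\infty(\R^2)$, it follows that $q_1=q_2$. The last assertion of Theorem 2 is obtained exactly as Corollary 1. $\square$

\begin{thebibliography}{99}

\bibitem{CS} K. Chadan and P.C. Sabatier, \emph{Inverse Problems in Quantum Scattering Theory}, 2nd ed., Springer, 1989.

\bibitem{CH} T.J. Christiansen and P.D. Hislop, Some remarks on resonances in even-dimensional Euclidean scattering, \emph{Trans. Amer. Math. Soc.}, 368 (2016), 1361--1385.

\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory}, 4th ed., Springer, 2019.

\bibitem{ER3} G. Eskin and J. Ralston, The inverse backscattering problem in three dimensions, \emph{Comm. Math. Phys.}, 124 (1989), 169--215.

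\bibitem{ER2} G. Eskin and J. Ralston, Inverse backscattering in two dimensions, \emph{Comm. Math. Phys.}, 138 (1991), 451--486.

\bibitem{FP} N. Filonov and A. Pushnitski, Spectral asymptotics of Pauli operators and orthogonal polynomials in complex domains, \emph{Comm. Math. Phys.}, 264 (2006), 759--772.

\bibitem{Fr} K. Friedrichs, On certain inequalities and characteristic value problems for analytic functions and for functions of two variables, \emph{Trans. Amer. Math. Soc.}, 41 (1937), 321--364.

\bibitem{HZZZ} G. Hu, Y. Zhang, T. Zheng and J. Zou, A Paley--Wiener-type theorem with applications to inverse medium scattering for the Schr\"odinger equation, arXiv:2610.39142.

\bibitem{Kl} M.V. Klibanov, Phaseless inverse scattering problems in three dimensions, \emph{SIAM J. Appl. Math.}, 74 (2014), 392--410; arXiv:1303.0923.

\bibitem{KR} M.V. Klibanov and V.G. Romanov, Reconstruction formula for a 3-d phaseless inverse scattering problem for the Schr\"odinger equation, arXiv:1412.8210.

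\bibitem{Lu} D.H. Luecking, Finite rank Toeplitz operators on the Bergman space, \emph{Proc. Amer. Math. Soc.}, 136 (2008), 1717--1723.

\bibitem{Nov} R.G. Novikov, Explicit formulas and global uniqueness for phaseless inverse scattering in multidimensions, arXiv:1412.5006.

\bibitem{OPS} P. Ola, L. P\"aiv\"arinta and V. Serov, Recovering singularities from backscattering in two dimensions, \emph{Comm. Partial Differential Equations}, 26 (2001), 697--715.

\bibitem{RS} Rakesh and M. Salo, The fixed angle scattering problem and wave equation inverse problems with two measurements, \emph{Inverse Problems}, 36 (2020), 035005.

\bibitem{RU} Rakesh and G. Uhlmann, Uniqueness for the inverse backscattering problem for angularly controlled potentials, \emph{Inverse Problems}, 30 (2014), 065005.

\bibitem{ST} N. Shenk and D. Thoe, Resonant states and poles of the scattering matrix for perturbations of $-\Delta$, \emph{J. Math. Anal. Appl.}, 37 (1972), 467--491.

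\bibitem{St1} P. Stefanov, A uniqueness result for the inverse back-scattering problem, \emph{Inverse Problems}, 6 (1990), 1055--1064.

\bibitem{St2} P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, \emph{Comm. Partial Differential Equations}, 17 (1992), 55--68.

\bibitem{SU} P. Stefanov and G. Uhlmann, Inverse backscattering for the acoustic equation, \emph{SIAM J. Math. Anal.}, 28 (1997), 1191--1204.

\bibitem{Sy} J. Sylvester, Discreteness of transmission eigenvalues via upper triangular compact operators, \emph{SIAM J. Math. Anal.}, 44 (2012), 341--354.

\bibitem{Ve} I.N. Vekua, \emph{New Methods for Solving Elliptic Equations}, North-Holland, 1967.

\bibitem{Wa} J.-N. Wang, Inverse backscattering problem for the acoustic equation in even dimensions, \emph{J. Math. Anal. Appl.}, 220 (1998), 676--698.

\bibitem{XZZ} X. Xu, B. Zhang and H. Zhang, Uniqueness in inverse scattering problems with phaseless far-field data at a fixed frequency, arXiv:1709.07878.

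\bibitem{ZG} D. Zhang and Y. Guo, Uniqueness results on phaseless inverse scattering with a reference ball, arXiv:1802.03592.

\end{thebibliography}

\end{document}
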